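\documentclass[a4paper, 11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath, amssymb}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Sm}{\mathrm{Sm}}
\newcommand{\Sch}{\mathrm{Sch}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\mot}{\mathrm{mot}}
\newcommand{\lto}{\longrightarrow}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vdim}{vdim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

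\title{On cdh descent for motivic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Morel and Voevodsky proved that the blowup square of a smooth scheme along a smooth center becomes a pushout of motivic spaces after one suspension, and they left open whether the suspension is needed. We show that it is needed, but that connected spaces do not see the defect: over any field, every connected motivic space carries these squares to cartesian squares. Over a quasi-compact, quasi-separated base of valuative dimension $d$, the same holds for every $d$-connected motivic space.

It follows that in characteristic zero the Nisnevich and cdh versions of the unstable motivic homotopy category have the same connected objects, although the comparison functor between them is not an equivalence.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

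Let $S$ be a quasi-compact, quasi-separated (qcqs) scheme. By a \emph{smooth pair} $(X,Z)$ we mean a closed immersion $Z \hookrightarrow X$ of smooth, finitely presented $S$-schemes. Blowing it up gives a cartesian square of smooth $S$-schemes
\begin{equation}\label{eq:square}
\begin{tikzcd}
 E \ar[d]\ar[r, hook] & \Bl_{Z}(X) \ar[d] \\
 Z \ar[r, hook] & X.
\end{tikzcd}
\end{equation}
A presheaf satisfies \emph{smooth blowup excision} if it carries all squares \eqref{eq:square} to cartesian squares. Over a field of characteristic zero, this is exactly the condition under which a Nisnevich sheaf on smooth schemes extends to a cdh sheaf on singular ones \cite[\S 4]{VoeCdh}.

Much is known for invariants with values in spectra. Algebraic $K$-theory satisfies smooth blowup excision \cite{Thomason}. Homotopy $K$-theory, and indeed every theory represented by a motivic spectrum, satisfies excision for all abstract blowups \cite{Haesemeyer, Cisinski}. So does $K$-theory itself once the centers are replaced by their formal completions. This is due to Kerz, Strunk, and Tamme in the Noetherian case \cite{KST18}, and to Kelly, Saito, and Tamme for qcqs derived schemes \cite{KST24}.

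These theorems do not apply to unstable invariants, such as vector bundles of a fixed rank. Write
\[
P(X,Z) = \Bl_{Z}(X) \sqcup_{E} Z
\]
for the pushout in Nisnevich sheaves of spaces. Morel and Voevodsky proved that $P(X,Z) \to X$ becomes a motivic equivalence after one simplicial suspension, and they noted that they did not know whether it is one already before suspending \cite[\S 3, Prop.~2.29, Rem.~2.30]{MV}. The same suspension reappears in Voevodsky's comparison of the Nisnevich and cdh motivic homotopy categories \cite{VoeCdh}. The following example shows that it cannot simply be removed.

\begin{ex}\label{ex:counter}
Let $k$ be a field and $n \geq 2$. Let $X$ be $\G_{m}^{n}$ or an abelian variety of dimension $n$ over $k$, let $Z$ be the origin, and put $P = P(X,Z)$. We claim that $P \to X$ is not a motivic equivalence.

Since $E \to \Bl_{Z}(X)$ is a monomorphism, $P$ is a sheaf of sets. If $T$ is the henselization of a smooth $k$-scheme at a point, then
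\[
P(T) = \bigl(\Bl_{Z}(X)(T) \setminus E(T)\bigr) \sqcup Z(T).
\]
As $T$ is integral, a map in the first set sends the generic point of $T$ into $X \setminus Z$, and it is therefore determined by its composite to $X$. Hence $P$ is a subsheaf of $X$. It is a proper subsheaf: the map $\Spec(\cO^{h}_{X,Z}) \to X$ does not factor through $Z$, and it does not lift to the blowup because the maximal ideal is not principal.

The sheaf $X$ is $\A^{1}$-invariant on smooth $k$-schemes. So is each of its subsheaves, because a section over $\A^{1}_{T}$ has the same image in $X(\A^{1}_{T})$ as the pullback of its restriction to the zero section. Thus $P \to X$ is a map between motivic spaces which is not an equivalence.
\end{ex}

The sheaves in this example are far from connected. Our main result says that connectivity is all that is missing. Over a general base, the amount of connectivity we need is measured by the valuative dimension, the invariant which bounds negative $K$-theory in \cite[Thm.~B]{KST24}. Unless stated otherwise, connectivity refers to Nisnevich homotopy sheaves.

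\begin{introthm}\label{thmA}
Let $S$ be a qcqs scheme, and let $F$ be a motivic space over $S$. Assume that one of the following holds.
\begin{enumerate}
\item $\vdim(S) \leq d < \infty$ and $F$ is $d$-connected.
\item $F$ is Zariski-locally connected.
\end{enumerate}
Then for every smooth pair $(X,Z)$ over $S$ the square of spaces
\[
\begin{tikzcd}
 F(X) \ar[d]\ar[r] & F(Z) \ar[d] \\
 F(\Bl_{Z}(X)) \ar[r] & F(E)
\end{tikzcd}
\]
is cartesian. In particular, every connected motivic space over a field satisfies smooth blowup excision.
\end{introthm}

The field may be finite or imperfect, and nothing is assumed about the fundamental group of $F$.

For a field $k$, let $\cH(k)$ be the $\infty$-category of motivic spaces, and let $\cH_{\cdh}(k)$ be the $\infty$-category of $\A^{1}$-invariant cdh sheaves of spaces on separated $k$-schemes of finite type.

\begin{introthm}\label{thmB}
Let $k$ be a field of characteristic zero. The restriction functor $\cH_{\cdh}(k) \to \cH(k)$ is not an equivalence, but it induces an equivalence between the full subcategories of connected objects.
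\end{introthm}

Thus every connected motivic space has a unique extension to singular varieties which satisfies cdh descent, and this extension is $\A^{1}$-invariant. Theorem~\ref{thmA} also answers the question of Morel and Voevodsky positively for a large class of varieties, and it has a consequence for vector bundles whose statement involves no homotopy theory.

\begin{cor}\label{cor:applications}
\leavevmode
\begin{enumerate}
\item Let $(X,Z)$ be a smooth pair over a perfect field, with $X$ $\A^{1}$-chain connected. Then \eqref{eq:square} is a pushout of motivic spaces.
\item Let $(X,Z)$ be a smooth pair over a field or over $\Z$, with $X$ affine. Let $Y \to \Bl_{Z}(X)$ be a torsor under a vector bundle, with $Y$ affine, and let $D \subseteq Y$ be the preimage of $E$. Then a vector bundle on $Y$ is a pullback from $X$ if and only if its restriction to $D$ is a pullback from $Z$.
\end{enumerate}
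\end{cor}

Assertion (1) applies to every smooth proper $\A^{1}$-connected variety \cite[Thm.~2.4.3]{AsokMorel}.

\begin{rem}
These results complement the theorems of \cite{KST24} and do not strengthen them: they concern $\A^{1}$-invariant theories and give no new information on $K$-groups. Theorem~\ref{thmB} depends on resolution of singularities, whereas Theorem~\ref{thmA} does not. We have not been able to decide whether the bound in Theorem~\ref{thmA}(1) is optimal for $d>0$.
\end{rem}

\subsection*{Structure of the arguments and the paper}

Excision is immediate for the linear pairs $(\A^{n}_{Z}, Z)$, and every smooth pair is locally an \'etale neighbourhood of a linear one. For spectra this suffices. For spaces, one also has to show that a section over the blowup of the neighbourhood extends to the blowup of the linear pair, and this is what fails in Example~\ref{ex:counter}.

For connected $F$ we construct the extension one variable at a time. A section is trivial away from some hypersurface containing the center. In Section~\ref{sec:presentation} we project to an affine line in such a way that this hypersurface becomes finite and the center lands in the zero section. Gluing with the trivial section then turns one henselian coordinate into a polynomial one. In Section~\ref{sec:excision} we iterate this to prove Theorem~\ref{thmA}. Section~\ref{sec:applications} contains the proofs of Theorem~\ref{thmB} and Corollary~\ref{cor:applications}, and Section~\ref{sec:preliminaries} collects the facts we need.

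\subsection*{Related work}

Extending a generically trivial object along an \'etale neighbourhood in an affine line is a classical method. It underlies Lindel's work on the Bass--Quillen conjecture \cite{Lindel} and Gabber's presentation lemma \cite{CTHK}. Proposition~\ref{prop:presentation} is an easy henselian form of that lemma which keeps track of the center. Morel used the method to prove that connectedness can be tested on fields \cite[Lemma~6.1.3]{MorelConn}, and to study non-abelian cohomology with supports in codimension two \cite[Ch.~2]{MorelBook}. Its use over a higher-dimensional base, with a shift in connectivity, goes back to Schmidt and Strunk \cite{SchmidtStrunk}.

The sheaf in Example~\ref{ex:counter} is closely related to the sheaves of $\A^{1}$-connected components of non-uniruled surfaces studied by Balwe, Hogadi, and Sawant \cite{BHS}. Annala, Hoyois, and Iwasa study smooth blowup excision for sheaves of spectra without assuming $\A^{1}$-invariance \cite{AHI}.

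\section{Preliminaries on motivic spaces}\label{sec:preliminaries}

Throughout, $S$ is a qcqs scheme, and connected spaces are non-empty.

\subsection{Motivic spaces}

We write $\Sm_{S}$ for the category of smooth, finitely presented $S$-schemes. A \emph{motivic space} over $S$ is an $\A^{1}$-invariant Nisnevich sheaf of spaces on $\Sm_{S}$. We denote the localization functor onto motivic spaces by $L_{\mot}$. A motivic space is \emph{$d$-connected} if its $d$-truncation as a Nisnevich sheaf is terminal, and \emph{connected} if it is $0$-connected. It is \emph{Zariski-locally connected} if the Zariski sheafification of the presheaf $\pi_{0}F$ is terminal.

We extend $F$ to all qcqs $S$-schemes by left Kan extension. The extension carries cofiltered limits with affine transition maps to filtered colimits. Call an $S$-scheme \emph{pro-smooth} if it is such a limit of objects of $\Sm_{S}$. For pro-smooth $T$ we have $F(T) \simeq F(\A^{1}_{T})$. Moreover, $F$ carries finitely presented Nisnevich squares over $T$ to cartesian squares, since these descend to a finite stage.

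\subsection{Smooth pairs}

A \emph{smooth germ} is the henselization $X$ of some $X_{0} \in \Sm_{S}$ at a point $x$. If $s \in S$ is the image of $x$, the fibre $X_{s}$ is a regular local scheme. We write $\eta_{X}$ for its generic point. A \emph{local pair} $(X,Z)$ \emph{of codimension $n$} is the henselization of a smooth pair $(X_{0}, Z_{0})$ at a point of $Z_{0}$ where the codimension is $n$.

For a smooth pair, or a limit of smooth pairs along affine \'etale base changes, we write
\[
F(P(X,Z)) = F(\Bl_{Z}(X)) \times_{F(E)} F(Z).
\]
This is compatible with such limits because blowups commute with flat base change.

\begin{lemma}\label{lem:linear}
Let $F$ be a motivic space, $Z$ a smooth germ, and $j \geq 0$. Then $F(P(\A^{j}_{Z}, 0 \times Z)) \simeq F(Z)$.
\end{lemma}

\begin{proof}
For $j=0$ the blowup is empty. For $j>0$ the exceptional divisor is the zero section of a line bundle whose total space is the blowup. By Zariski descent and $\A^{1}$-invariance, $F$ inverts this inclusion.
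\end{proof}

\begin{lemma}[Morel--Voevodsky]\label{lem:loops}
Let $F$ be a pointed motivic space and $(X,Z)$ a smooth pair. Then $\Omega F(X) \to \Omega F(P(X,Z))$ is an equivalence.
\end{lemma}

\begin{proof}
Put $U = X \setminus Z$. By \cite[\S 3, Prop.~2.29]{MV}, the map $P(X,Z)/U \to X/U$ is a motivic equivalence. This is stated there for Noetherian bases of finite dimension. The general case follows by Noetherian approximation, since the blowup of a smooth pair commutes with arbitrary change of the base.

Consequently, the map $F(X) \to F(P(X,Z))$ of pointed spaces over $F(U)$ is an equivalence on the fibres over the base point. The long exact homotopy sequences show that it is an isomorphism on $\pi_{i}$ for all $i \geq 1$.
\end{proof}

\subsection{Connectivity and valuative dimension}

For the valuative dimension we refer to \cite{Jaffard} and \cite[\S 2.3]{EHIK}. We only use that it does not increase under localization, and that every ring $R$ satisfies
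\begin{equation}\label{eq:jaffard}
\dim R[t_{1}, \dots, t_{m}] \leq \vdim R[t_{1}, \dots, t_{m}] = \vdim(R) + m.
\end{equation}

\begin{dfn}
A motivic space $F$ is \emph{sufficiently connected} if for every smooth germ $X$ the spaces $F(X)$ and $F(\Spec(\cO_{X,\eta_{X}}))$ are connected.
\end{dfn}

\begin{lemma}\label{lem:sufficient}
Each of the two hypotheses of Theorem~\ref{thmA} implies that $F$ is sufficiently connected.
\end{lemma}

\begin{proof}
In both cases $F$ is connected, so its stalks $F(X)$ are connected. Put $T = \Spec(\cO_{X,\eta_{X}})$. This is a local pro-smooth scheme, so $F(T)$ is connected if $F$ is Zariski-locally connected.

Assume now that $\vdim(S) \leq d$ and that $F$ is $d$-connected. Let $s \in S$ be the image of the closed point of $X$, and put $R = \cO_{S,s}$. A choice of \'etale coordinates makes $T$ pro-\'etale over the local scheme of $\A^{m}_{R}$ at the generic point $\xi$ of the closed fibre. A chain of primes ending in $\xi$ can be prolonged by $m$ steps inside that fibre. Hence \eqref{eq:jaffard} gives
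\[
\dim(T) \leq \dim(\cO_{\A^{m}_{R}, \xi}) \leq \dim(\A^{m}_{R}) - m \leq d.
\]
The Nisnevich $\infty$-topos of a qcqs scheme of Krull dimension $\leq d$ has homotopy dimension $\leq d$ \cite[Thm.~3.18]{ClausenMathew}. The restriction of $F$ to the small Nisnevich site of $T$ is a $d$-connected sheaf, so its space of global sections is connected \cite[Lemma~7.2.1.7]{HTT}.
\end{proof}

\section{Presentations of local pairs}\label{sec:presentation}

\begin{prop}\label{prop:presentation}
Let $(X,Z)$ be a local pair of codimension $n \geq 1$. Let $g \in \cO(X)$ be a function which vanishes on $Z$ but not at $\eta_{X}$, and let $W \subseteq X$ be its zero scheme. Then there are a closed subscheme $V \subseteq X$ containing $Z$ and an $S$-morphism $\varphi \colon X \to \A^{1}_{V}$ with the following properties.
\begin{enumerate}
\item $(V,Z)$ is a local pair of codimension $n-1$. The restriction of $\varphi$ to $V$ is the zero section, and $\varphi^{-1}(0 \times Z) = Z$.
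\item The restriction of $\varphi$ to $W$ is a finitely presented closed immersion.
\item $\varphi$ exhibits $X$ as a cofiltered limit of affine \'etale $\A^{1}_{V}$-schemes $T$ for which $T \times_{\A^{1}_{V}} W \to W$ is an isomorphism.
\end{enumerate}
\end{prop}

\begin{proof}
Write $(X,Z)$ as the henselization of $(X_{0},Z_{0})$ at $x$. Let $\kappa$ be the residue field of $x$ and $s$ its image in $S$. After shrinking $X_{0}$, there is an \'etale map $(x_{1}, \dots, x_{m}) \colon X_{0} \to \A^{m}_{S}$ such that $Z_{0}$ is defined by $x_{1} = \dots = x_{n} = 0$ \cite[Cor.~17.12.2]{EGAIV4}. Let $V \subseteq X$ be defined by $x_{1}=0$. Then $(V,Z)$ is a local pair of codimension $n-1$.

\emph{Choice of a direction.}
Let $\bar x_{i} \in \kappa$ be the value of $x_{i}$ at $x$. The ring $\cO(X_{s})$ is ind-\'etale over $\kappa(s)[x_{1}, \dots, x_{m}]$. Hence there is a unique local $\kappa(s)$-algebra map
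\[
\tau \colon \cO(X_{s}) \lto \kappa[[u_{1}, \dots, u_{m}]], \qquad x_{i} \mapsto \bar x_{i} + u_{i},
\]
which induces the identity on residue fields. Its restriction to $\kappa(s)[x_{1}, \dots, x_{m}]$ is flat. Therefore $\tau$ is flat, and being local it is injective. Since $g$ does not vanish at $\eta_{X}$, the power series $\tau(g)$ is non-zero. By \cite[Ch.~VII, \S 3, no.~7]{Bourbaki}, there are integers $e_{2}, \dots, e_{m} \geq 1$ such that
\begin{equation}\label{eq:nonzero}
\tau(g)(u, u^{e_{2}}, \dots, u^{e_{m}}) \neq 0 \quad \text{in } \kappa[[u]].
\end{equation}

\emph{Construction of $\varphi$.}
Put $y_{i} = x_{i} - x_{1}^{e_{i}}$ for $i \geq 2$. The map $(y_{2}, \dots, y_{m}) \colon X \to \A^{m-1}_{S}$ restricts on $V$ to the pro-\'etale map $(x_{2}, \dots, x_{m})$. As $X$ is henselian, it lifts uniquely to a retraction $\rho \colon X \to V$. Set
\[
\varphi = (x_{1}, \rho) \colon X \lto \A^{1}_{V}.
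\]
Then (1) holds. Both $X$ and $\A^{1}_{V}$ are pro-\'etale over $\A^{m}_{S}$, the former via $(x_{1}, y_{2}, \dots, y_{m})$, and $\varphi$ is a map over $\A^{m}_{S}$ which is an isomorphism on residue fields at $x$. Thus $\varphi$ identifies $X$ with the henselization of $\A^{1}_{V}$ at the origin of its closed fibre.

The completion of the closed fibre of $\rho$ is $\Spec(\kappa[[u]])$. On it we have $x_{1} = u$, and $x_{i} = \bar x_{i} + u^{e_{i}}$ for $i \geq 2$. By uniqueness of \'etale lifts, the image of $g$ in $\kappa[[u]]$ is the series \eqref{eq:nonzero}. So the closed fibre of $W \to V$ is $\Spec(\kappa[x_{1}]/(x_{1}^{r}))$ for some $r \geq 1$.

\emph{Proof of (2) and (3).}
Let $T \to \A^{1}_{V}$ be an affine \'etale neighbourhood of $\varphi(x)$, with trivial residue field extension, on which $g$ is defined. The zero scheme of $g$ in $T$ is quasi-finite over $V$ at the marked point. Since $V$ is henselian, its local scheme at that point is open and closed in it, and is finite over $V$ \cite[Thm.~18.5.11]{EGAIV4}. This local scheme is then henselian, so it equals $W$. In particular, $W$ is finite and finitely presented over $V$. The map $\cO(V)[x_{1}] \to \cO(W)$ is surjective modulo the maximal ideal of $\cO(V)$, hence surjective by Nakayama's lemma. This proves (2).

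The inclusion $W \to T$ gives a section of the affine \'etale map $T \times_{\A^{1}_{V}} W \to W$, so this fibre product is a disjoint union $W \sqcup W'$. Replace $T$ by a principal open neighbourhood of the marked point which misses $W'$. It still contains the local scheme $W$. Thus the neighbourhoods as in (3) are cofinal.
\end{proof}

\begin{cor}\label{cor:gluing}
In the situation of Proposition~\ref{prop:presentation}, let $B$ be a pro-smooth $S$-scheme with an $S$-morphism to $\A^{1}_{V}$. Put $B' = B \times_{\A^{1}_{V}} X$, and let $B^{\circ} \subseteq B$ and $B'^{\circ} \subseteq B'$ be the complements of the preimages of $W$. Then for every motivic space $F$ the map
\[
F(B) \lto F(B') \times_{F(B'^{\circ})} F(B^{\circ})
\]
is an equivalence.
\end{cor}

\begin{proof}
With $X$ replaced by one of the schemes $T$ from Proposition~\ref{prop:presentation}(3), this is Nisnevich excision. Now pass to the filtered colimit over $T$.
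\end{proof}

\section{Blowup excision for connected motivic spaces}\label{sec:excision}

For a local pair $(X,Z)$ and an integer $j \geq 0$, we abbreviate
\[
P_{j}(X,Z) = P(\A^{j}_{X},\, 0 \times Z).
\]
We only need the case $j=0$ of the next proposition, but the induction requires all $j$.

\begin{prop}\label{prop:connected}
Let $F$ be a pointed, sufficiently connected motivic space. Then $F(P_{j}(X,Z))$ is connected for every local pair $(X,Z)$ and every $j \geq 0$.
\end{prop}

\begin{proof}
We use induction on the codimension $n$ of $(X,Z)$, for all $j$ at once. If $n=0$, then $X=Z$. By Lemma~\ref{lem:linear} the space in question is $F(Z)$, which is connected.

Let $n \geq 1$, and let $\sigma$ be a point of $F(P_{j}(X,Z))$. We show that $\sigma$ lies in the component of the base point $*$. The scheme $\A^{j}_{X \setminus Z}$ does not meet the center, so it is an open subscheme of $\Bl_{0 \times Z}(\A^{j}_{X})$, and we may restrict $\sigma$ to it. Since $n \geq 1$, the point $\eta_{X}$ does not lie in $Z$. Therefore $\Spec(\cO_{X,\eta_{X}})$ is the limit of the principal open subschemes $X_{g}$, where $g$ runs through the functions which vanish on $Z$ but not at $\eta_{X}$. The space
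\[
F\bigl(\A^{j}_{\Spec(\cO_{X,\eta_{X}})}\bigr) \simeq F(\Spec(\cO_{X,\eta_{X}}))
\]
is connected. Hence there are such a $g$ and a path $\gamma$ in $F(\A^{j}_{X_{g}})$ from the restriction of $\sigma$ to $*$.

Choose $V$ and $\varphi$ for this $g$ as in Proposition~\ref{prop:presentation}. Regard $\A^{j+1}_{V}$ as a scheme over $\A^{1}_{V}$ via the last coordinate, and put
\[
B = \Bl_{0 \times Z}(\A^{j+1}_{V}).
\]
The map $\varphi$ is flat and $\varphi^{-1}(0 \times Z) = Z$. So in the notation of Corollary~\ref{cor:gluing} we have
\[
B' = \Bl_{0 \times Z}(\A^{j}_{X}).
\]
Moreover, $\varphi$ induces an isomorphism between the centers of these two blowups, and hence between their exceptional divisors. As $Z \subseteq W$, we have $B'^{\circ} = \A^{j}_{X_{g}}$. Thus Corollary~\ref{cor:gluing} gives a cartesian square of pointed spaces
\[
\begin{tikzcd}
 F(P_{j+1}(V,Z)) \ar[d]\ar[r] & F(B^{\circ}) \ar[d] \\
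 F(P_{j}(X,Z)) \ar[r] & F(\A^{j}_{X_{g}}).
\end{tikzcd}
\]
The triple $(\sigma, *, \gamma)$ defines a point of $F(P_{j+1}(V,Z))$ which lifts $\sigma$. The local pair $(V,Z)$ has codimension $n-1$, so this space is connected by induction. Hence the lift, and with it $\sigma$, lies in the component of the base point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
By Lemma~\ref{lem:sufficient}, it suffices to treat a sufficiently connected $F$. This property is inherited by the restriction of $F$ to any finitely presented \'etale $S$-scheme, and the assertion is Nisnevich-local on $S$. As $F$ has sections Nisnevich-locally on $S$, we may assume that it is pointed.

Fix a smooth pair $(X,Z)$. For $X'$ \'etale and finitely presented over $X$, put
\[
F_{1}(X') = F(X'), \qquad F_{2}(X') = F(P(X',\, X' \times_{X} Z)).
\]
Blowups commute with \'etale base change, so $F_{1} \to F_{2}$ is a map of pointed sheaves on the small Nisnevich site of $X$.

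Both sheaves are connected. Indeed, this is a condition on the sheaves of sets $\pi_{0}$, so it can be checked on stalks. The stalks of $F_{1}$ are connected by assumption. At points not lying over $Z$ the two sheaves have the same stalks, and at points over $Z$ the stalks of $F_{2}$ are connected by Proposition~\ref{prop:connected}.

By Lemma~\ref{lem:loops}, the map $\Omega F_{1} \to \Omega F_{2}$ is an equivalence. In any $\infty$-topos, the loop functor is conservative on pointed connected objects \cite[Lemma~7.2.2.11]{HTT}. Hence $F_{1} \to F_{2}$ is an equivalence, and we conclude by taking global sections.
\end{proof}

\section{Cdh descent and applications}\label{sec:applications}

\subsection{Comparison with the cdh topology}

We need the following lemma of Morel \cite[Lemma~6.1.3]{MorelConn}. We include the proof, since Section~\ref{sec:presentation} makes it short.

\begin{lemma}\label{lem:fields}
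Let $k$ be a perfect field, and let $F$ be a motivic space over $k$ such that $F(\Spec(L))$ is connected for every finitely generated field extension $L/k$. Then $F$ is connected.
\end{lemma}

\begin{proof}
Choose a base point in $F(\Spec(k))$. We show that $F(X)$ is connected for each smooth germ $X$ by induction on $\dim(X)$. The case of dimension zero is the hypothesis.

Otherwise, write $X$ as the henselization of $X_{0}$ at $x$. As $k$ is perfect, the closure of $x$ is smooth at $x$, so near $x$ it lies in a smooth hypersurface. This gives a local pair $(X,Z)$ of codimension one. Let $\sigma \in F(X)$. The value of $F$ at the generic point of $X$ is a filtered colimit of connected spaces. So $\sigma$ becomes trivial on $X_{g}$ for some non-zero $g$ vanishing on $Z$. By Corollary~\ref{cor:gluing} with $B = \A^{1}_{V}$, it lifts to $F(\A^{1}_{V}) \simeq F(V)$, which is connected by induction.
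\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\Sch_{k}$ be the category of separated $k$-schemes of finite type. We use the following theorem of Voevodsky, which rests on resolution of singularities: restriction to smooth schemes identifies the cdh sheaves of spaces on $\Sch_{k}$ with those Nisnevich sheaves of spaces on $\Sm_{k}$ which satisfy smooth blowup excision. See \cite[\S 4]{VoeCdh}, together with the description of sheaves for a complete, bounded, regular cd-structure in \cite[\S 3]{VoeCd}.

A cdh sheaf $G$ is $\A^{1}$-invariant as soon as its restriction to $\Sm_{k}$ is, because $G \to G(\A^{1} \times -)$ is a map of cdh sheaves. Hence $\cH_{\cdh}(k) \to \cH(k)$ is fully faithful, and its essential image consists of the motivic spaces which satisfy smooth blowup excision.

If all motivic spaces had this property, every map $P(X,Z) \to X$ would be a motivic equivalence. This contradicts Example~\ref{ex:counter}, so the functor is not an equivalence. On the other hand, its essential image contains all connected motivic spaces by Theorem~\ref{thmA}.

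It remains to see that $G \in \cH_{\cdh}(k)$ is connected as a cdh sheaf if and only if its restriction $F$ is connected as a Nisnevich sheaf. If $F$ is connected, so is $G$, because every object of $\Sch_{k}$ has a cdh covering by smooth schemes. Conversely, every cdh covering of an integral scheme has a section over a dense open subscheme. So if $G$ is connected, then $F(\Spec(L))$ is connected for all finitely generated fields $L/k$, and Lemma~\ref{lem:fields} applies.
\end{proof}

\subsection{Pushouts and vector bundles}

A smooth scheme $X$ over a perfect field $k$ is \emph{$\A^{1}$-chain connected} if, for every finitely generated field extension $L/k$, the set $X(L)$ is non-empty and any two of its points are joined by a chain of morphisms $\A^{1}_{L} \to X$.

\begin{proof}[Proof of Corollary~\ref{cor:applications}]
(1) Put $P = P(X,Z)$. For every finitely generated field $L/k$, the map $P(L) \to X(L)$ is bijective. A morphism $\A^{1}_{L} \to X$ either factors through $Z$, or pulls the ideal of $Z$ back to an invertible ideal and so lifts to the blowup. In both cases it lifts to $P$. Hence any two points of $P(L)$ are joined by a chain of affine lines in $P$.

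For any sheaf $Q$, the map $Q \to \pi_{0}(L_{\mot}Q)$ is an epimorphism of Nisnevich sheaves \cite[\S 2, Cor.~3.22]{MV}. It follows that $L_{\mot}P$ and $L_{\mot}X$ take connected values on all such $L$. By Lemma~\ref{lem:fields}, both are connected. By Theorem~\ref{thmA}, the map $L_{\mot}P \to L_{\mot}X$ induces an equivalence on mapping spaces into every connected motivic space. It is therefore an equivalence by the Yoneda lemma.

(2) The condition is clearly necessary. For the converse, we may assume that $X$ is connected and $Z \neq X$, so that the given bundle has constant rank $r$. Let $F = L_{\mot}\Gr_{r}$, where $\Gr_{r}$ is the infinite Grassmannian. Over a field or over $\Z$, the set $\pi_{0}F(T)$ is naturally identified with the set of isomorphism classes of vector bundles of rank $r$ on $T$, for every smooth affine $T$ \cite[Thm.~1]{AHW}. In particular, $F$ is Zariski-locally connected.

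The maps $Y \to \Bl_{Z}(X)$ and $D \to E$ are motivic equivalences. Thus Theorem~\ref{thmA} gives
\[
F(X) \simeq F(Y) \times_{F(D)} F(Z),
\]
and the map
\[
\pi_{0}F(X) \lto \pi_{0}F(Y) \times_{\pi_{0}F(D)} \pi_{0}F(Z)
\]
is surjective. All four schemes are smooth and affine, so this is the assertion.
\end{proof}

\end{document}
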